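\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\vr}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\ff}{\mathbf f}
\newcommand{\nn}{\mathbf n}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\BS}{\mathsf B}
\newcommand{\sA}{\mathsf A}
\newcommand{\sa}{\mathsf a}
\newcommand{\sT}{\mathsf T}
\newcommand{\ddt}{\frac{d}{dt}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
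\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Non-convergence of the Lax--Friedrichs finite volume scheme\\ for the barotropic compressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Convergence theorems for finite volume approximations of the multidimensional compressible Euler equations, with or without noise, give a limit only along a subsequence unless the exact solution is regular. We prove that the subsequence cannot be removed. For every adiabatic exponent and every constant viscosity coefficient we construct \emph{one fixed} initial datum for which the semi-discrete Lax--Friedrichs scheme, started from exact cell averages, has no limit under dyadic mesh refinement, even in the sense of distributions. The datum is a stationary solution, lies in $W^{1,p}$ for all $p<\infty$, and is uniformly close to a state of rest. The numerical solutions have a continuum of accumulation points that are continuous, energy conserving solutions. No force is applied. The same datum rules out convergence in law for every multiplicative noise acting transversally to the flow. The proof rests on a mesh-independent estimate for sound waves that does not require a Lipschitz velocity.
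\end{abstract}

\tableofcontents

\section{Introduction}
A flow computation is usually trusted once its output stops changing under mesh refinement. This paper asks whether that must eventually happen for the barotropic Euler system
\begin{equation}\label{P1}
d\vr+\Div(\vr u)\,dt=0,\qquad d(\vr u)+\big[\Div(\vr u\otimes u)+\nabla p(\vr)\big]dt=\Psi(\vr,\vr u)\,dW
\end{equation}
on $\T^3=\R^3/\mathbb Z^3$. Here $p(\vr)=a\vr^\gamma$ with $\gamma>1$, and $W$ is a cylindrical Wiener process. The question is already substantial for $\Psi=0$, and most of our work concerns that case.

\subsection{Compressible Euler Equations}
Entropy solutions in several dimensions are not unique \cite{DS,CDK}. The solutions responsible come from convex integration, and their existence does not tell us what a given scheme does. A Lipschitz solution, in contrast, is unique even among dissipative measure-valued solutions \cite{GSW}; see \cite{HKS} for the stochastic system.

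Hydrodynamic instability is a second source of non-uniqueness. Vishik \cite{V} used it for the forced incompressible equations; see also \cite{CFMS}. Recently Choi \cite{Choi} and Hou, Qin, Song and Zhang \cite{H1,H2} removed the force by means of a chain of unstable vortices, each of which sets off a larger one, as in Lorenz's picture of finite predictability \cite{Lo}. The paper \cite{H2} is the closest to ours. It uses two-layer radial vortices of zero circulation and their second angular mode, as we do. A claimed non-selection result for the incompressible vanishing viscosity limit is reported in \cite{H1}. These works concern planar incompressible flow, where smooth solutions are global. For a gas, the results we know either ask for derivatives of the vorticity \cite{Z} or give lifespans that grow very slowly as the Mach number decreases \cite{Ha}.

\subsection{Numerical Schemes}
Feireisl, Luk\'a\v cov\'a-Medvi\v dov\'a and Mizerov\'a \cite{FLM} proved, under a priori bounds, that Lax--Friedrichs approximations generate a dissipative measure-valued solution along a subsequence. Their Ces\`aro means converge along a further subsequence \cite{FLM1}. Chaudhary and Koley \cite{CK} extended these statements to \eqref{P1}, and obtained convergence of the whole family when a strong solution exists. Other schemes are treated in the same spirit in \cite{BMO,SWZ}.

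Computations suggest that the whole family need not converge. Elling \cite{E} observed numerical non-uniqueness. Fjordholm, K\"appeli, Mishra and Tadmor \cite{FKMT} found no convergence under refinement for a Kelvin--Helmholtz problem, and made this a main argument for measure-valued solutions. We know of no earlier proof that a standard scheme for the multidimensional Euler equations fails to converge for a fixed datum.

\subsection{Scope and Outline of the Paper}
We give such a proof for the scheme of \cite{FLM,CK}. Non-uniqueness for \eqref{P1} is not enough for this, since a scheme might select one solution. Error estimates do not help either: in our example the truncation error is amplified to order one in a time that tends to zero with the mesh size $h$. We therefore analyse the discrete dynamics directly. The contributions are the following.
\begin{itemize}
\item[(1)] We bound three material derivatives of the numerical solution uniformly in $h$, although its velocity gradient is unbounded. The Doppler amplification of sound is cancelled by a Lorentz boost built into the energy.
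\item[(2)] We show that a vortex cascade can be transmitted by sound, and that the scheme starts it by itself. Numerical viscosity erases the first vortex it cannot sustain, and the resulting pulse destabilizes the next larger one.
\item[(3)] We show that the phase of this pulse reaches the largest scale. Tuning the sizes of the vortices then prescribes different outcomes on different meshes.
\end{itemize}
Section~\ref{prelim} states the results and Section~\ref{vortex} constructs the datum. Sections~\ref{cons} and \ref{stab} treat consistency and stability. Section~\ref{casc} follows the cascade, and Sections~\ref{proof1} and \ref{proof2} prove the theorems.

\section{Preliminaries and Main Results}\label{prelim}
Rescaling time and velocity, we assume $p(\vr)=\vr^\gamma/\gamma$. We write $U=(\vr,m)$ with $m=\vr u$. The Euler flux is $\ff$, and $U_\infty=(1,0)$.

\subsection{Analytic framework}
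On $\R^2$ we put $\|g\|_{p,p'}=\|g\|_{L^p}+\|g\|_{L^{p'}}$, $\langle f,g\rangle=\int fg$, $\BS=\nabla^\perp\Delta^{-1}$ and $\Pi=\nabla^2\Delta^{-1}$. The symbol $\star$ denotes a bilinear expression with constant coefficients. A \emph{multiplier} $\mathcal T$ is a Fourier multiplier whose symbol is smooth and homogeneous of degree zero. We use the following facts.
\begin{itemize}
\item[(T1)] $\|[\mathcal T,a]g\|_2\lesssim\|a\|_{BMO}\|g\|_2$ \cite{CRW}, and $\|[\mathcal T,a]\nabla g\|_2\lesssim\|\nabla a\|_\infty\|g\|_2$ \cite{Ca}.
\item[(T2)] If $a$ is bounded in $C^{1/2}$, the kernel of $[\mathcal T,a]$ is dominated by an $L^{6/5}$ convolution kernel. So $[\mathcal T,a]$ maps $L^{3/2}$ to $L^2$ and $L^6$ to $L^\infty$.
\item[(T3)] $\|\nabla g\|_p^2\lesssim\|g\|_{p_1}\|\Delta g\|_{p_2}$ if $2/p=1/p_1+1/p_2$ and $2\le p_1,p_2<\infty$.
\item[(T4)] If $(\partial_t+u\cdot\nabla-\nu\Delta)g=g_1+\sqrt\nu\Div g_2$ and $|\Div u|\le1$, then $\ddt\|g\|_p^2\lesssim\|g\|_p^2+\|g_1\|_p^2+\|g_2\|_p^2$ for $2\le p<\infty$.
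\end{itemize}

\subsection{Numerical scheme}
Divide $\T^3$ into cubes $K$ of side $h=2^{-j}$. Let $\Div_h$ be the central difference divergence and $\Delta_h$ the standard discrete Laplacian. The scheme of \cite{CK} with a constant coefficient $\lambda>0$ is
\begin{equation}\label{scheme}
dU_K+\big(\Div_h\ff(U_h)\big)_K\,dt=\lambda h(\Delta_hU_h)_K\,dt+(0,\Psi(U_K))\,dW,\qquad U_K(0)=\frac1{|K|}\int_KU_0\,dx .
\end{equation}
We identify $U_h$ with a piecewise constant function and set $\nu=\lambda h$.

\subsection{Statements of main results}
\begin{Theorem}\label{main}
Let $\gamma>1$, $\lambda>0$, $0<\epsilon_0<1/2$ and $\Psi=0$. There are a time $T>0$, a datum $U_0$ and dyadic mesh sizes $h^i\to0$ with the following properties.
\begin{enumerate}
\item $U_0$ is a stationary solution of \eqref{P1}. It is independent of $x_3$, smooth away from one line, and belongs to $W^{1,p}(\T^3)$ for all $p<\infty$.
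\item The solutions $U_{h^i}$ of \eqref{scheme} exist on $[0,T]$ and satisfy $|U_{h^i}-U_\infty|\le\epsilon_0$.
\item The sequence $(U_{h^i})$ is relatively compact in $L^\infty((0,T)\times\T^3)$. Each accumulation point lies in $W^{1,p}((0,T)\times\T^3)$ for all $p<\infty$, solves \eqref{P1} with datum $U_0$, and conserves energy.
\item For every $t\in(0,T]$, the accumulation points have a continuum of distinct restrictions to $(0,t)\times\T^3$.
\end{enumerate}
In particular, $U_h$ has no limit in $\mathcal D'((0,t)\times\T^3)$ as $h=2^{-j}\to0$, for any $t\in(0,T]$.
\end{Theorem}

Next we allow noise. Call $\Psi=(\Psi_k)_{k\ge1}$ \emph{transversal} if $\Psi_k=\psi_k(x_1,x_2,\vr,m)e_3$, where the $\psi_k$ are $C^1$, vanish at $(\vr,m)=0$, and have summable Lipschitz constants in $(\vr,m)$. Such coefficients satisfy the hypotheses of \cite{CK}.

\begin{Theorem}\label{second}
Let $U_0$, $T$ and $h^i$ be as above.
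\begin{enumerate}
\item For every transversal noise, $U_{h^i}$ exists on $[0,T]$, and there is a test function $\varphi$ such that $\iint\vr_{h^i}\varphi\,dx\,dt$ does not converge in law.
\item For $\Psi=0$, there is a subsequence whose Ces\`aro means diverge in $\mathcal D'$. Along another subsequence, the averages $N^{-1}\sum_{i\le N}\delta_{U_{h^i}}$ converge to a Young measure that is not a Dirac mass on a set of positive measure.
\end{enumerate}
\end{Theorem}

\begin{Remark}
The bounds assumed in \cite{FLM,CK} hold along the sequence of Theorem~\ref{main}. The range $p<\infty$ is sharp: for a Lipschitz stationary datum, these bounds and weak--strong uniqueness \cite{GSW} force convergence. We do not treat time discretization, solution-dependent $\lambda$, or noise acting in the plane of the flow.
\end{Remark}

Until Section~\ref{proof2} we take $\Psi=0$, $m_3=0$ and data independent of $x_3$. The scheme is then two-dimensional.

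\section{Construction of the Initial Datum}\label{vortex}
In Subsections~\ref{s31}--\ref{s33}, $(r,\theta)$ are polar coordinates.

\subsection{An unstable vortex}\label{s31}
Let $\cH=L^2((1+|x|^2)^2dx)$, with norm $\|\cdot\|$. For radial $\bar\omega$ write $\bar u=\BS\bar\omega=r\Omega(r)e_\theta$ and
\[\cL g=-\bar u\cdot\nabla g-\BS g\cdot\nabla\bar\omega .\]
We smooth a two-layer vortex, as in \cite{CFMS}. The instability of such vortices is classical \cite{F}.

\begin{Lemma}\label{profile}
There is a radial $\bar\omega\in C_c^\infty(B_{1.8})$ of mean zero with the following property. The operator $\cL$ has an algebraically simple eigenvalue $\Lambda$ with $\sigma:=\re\Lambda\in(0.19,0.2)$, $\im\Lambda<-0.3$ and eigenfunction $g_0=g_0(r)e^{2i\theta}$. Apart from $\Lambda$ and $\bar\Lambda$, its spectrum lies in $\{\re\le\sigma/40\}$.
\end{Lemma}
\begin{proof}
Take $\bar\omega'=-2\eta_\delta(r-1)+b_\delta\eta_\delta(r-\sqrt3)$, where $\eta_\delta$ is a mollifier. Mean zero means $\int r^2\bar\omega'dr=0$, so $b_\delta\to2/3$. Since $\cL$ is skew-adjoint plus compact, its spectrum off the imaginary axis consists of eigenvalues. The generalized eigenfunctions are sums of modes $r^{-1}\bar\omega'X(r)e^{\pm im\theta}$ with $m\ge1$. For the sign $+$, $\cL$ acts on $X\in L^2(|\bar\omega'|dr)$ as $-iH_m$, where
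\[H_mX(r)=m\Omega(r)X(r)+\tfrac12\int\min(r/s,s/r)^mX(s)\bar\omega'(s)\,ds .\]
The skew part of $H_m$ couples different layers only and has norm $O((2/3)^m)$. This disposes of large $m$, uniformly in $\delta$.

For fixed $m$, rescale both layers to unit width. As $\delta\to0$, $H_m$ converges in norm. The limit is multiplication by real constants on functions with mean zero in each layer. On functions constant in each layer it is
\[\begin{pmatrix}2m/3-1&3^{-m/2-1}\\-3^{-m/2}&1/3\end{pmatrix},\qquad\text{with eigenvalues}\quad\frac{m-1}3\pm\sqrt{\frac{(m-2)^2}9-3^{-m-1}} .\]
These are real unless $m=2$, when they equal $1/3\pm i3^{-3/2}$. Take $\delta$ small.
\end{proof}

Fix this vortex and put $\sigma'=\sigma/10$. The transpose $\cL^Tg=\bar u\cdot\nabla g+\Delta^{-1}\curl(g\nabla\bar\omega)$ has a smooth eigenfunction $g_*=g_*(r)e^{-2i\theta}$ for $\Lambda$, normalized by $\langle g_*,g_0\rangle=1$. For $r\ge2$ it is a multiple of $r^{-2}e^{-2i\theta}$. For $F\ge0$ on $[t_0,t]$, set
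\[F^*(t)=\sup_{t_0\le s\le t}e^{\sigma'(t-s)}F(s).\]
The next lemma says that the unstable coordinate controls the whole perturbation. It uses the two-norm argument of \cite{BGS,Lin}.

\begin{Lemma}\label{lin}
If $\nu\ge0$ and $\|w\|_\infty+\|\Div w\|_\infty$ are small enough, every real solution of
$\partial_t\zeta+w\cdot\nabla\zeta-\nu\Delta\zeta=\cL\zeta+g_1+\sqrt\nu\Div g_2$
satisfies
\[\|\zeta\|^*\lesssim e^{\sigma'(t-t_0)}\|\zeta(t_0)\|+(\|g_1\|+\|g_2\|)^*+|\langle g_*,\zeta\rangle|^* .\]
\end{Lemma}
\begin{proof}
Approximate the compact part of $\cL$ by an operator of finite rank. This gives finitely many $f_i\in C_c^\infty$ with
\[\ddt\|\zeta\|^2\le\sigma'\|\zeta\|^2+C\Big(\|g_1\|^2+\|g_2\|^2+\sum_i|\langle f_i,\zeta\rangle|^2\Big).\]
After subtracting multiples of $g_*$ and $\bar g_*$, we may assume that $f_i$ annihilates $g_0$ and $\bar g_0$. The essential growth bound of $e^{t\cL}$ is zero. Hence $f_i(t)=e^{t\cL^T}f_i$ is $O(e^{\sigma t/30})$ in $\cH'$.

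The flow of $\bar u$ distorts Sobolev norms only polynomially, and the rest of $\cL^T$ gains a derivative. By Duhamel's formula, the first two derivatives of $f_i(t)$ are $O(e^{\sigma't/2})$ in $\cH'$. Now test the equation at time $s$ with $f_i(t-s)$. This bounds $|\langle f_i,\zeta\rangle|^*$ by the first two terms of the claimed estimate plus a small multiple of $\|\zeta\|^*$, which we absorb.
\end{proof}

\subsection{Escaping solutions}
An \emph{escaping solution with phase $\Theta$} is a solution $\omega$, $v=\BS\omega$, of the incompressible Euler equations on $\R\times\R^2$ which is bounded, has mean zero, is locally bounded in time with values in $\cH$, and satisfies
\[\|\omega-\bar\omega\|=O(e^{\sigma t}),\qquad\langle g_*,\omega-\bar\omega\rangle=e^{i\Theta+\Lambda t}+O(e^{2\sigma t})\qquad(t\to-\infty).\]
Existence will follow from Propositions~\ref{growth} and \ref{start}. Put $\sT^\Theta(t)=\int(v\otimes v-\bar u\otimes\bar u)\,dx$. This is the strength of Lighthill's quadrupole source of sound \cite{Li}.

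\begin{Lemma}\label{escape}
There is at most one escaping solution with a given phase. If one exists, then for all $R>1$ outside a countable set,
\begin{equation}\label{I}
I(\Theta):=\int_\R e^{-\Lambda t/R}\,\sT^\Theta_{11}(t)\,dt=l_1e^{-i\Theta}+l_2e^{i\Theta}\qquad\text{with }|l_1|\ne|l_2| .
\end{equation}
\end{Lemma}
\begin{proof}
A rotation reduces the first claim to $\Theta=0$. As in \cite{Gr}, there are approximate solutions
\[\omega^J=\bar\omega+\sum_{1\le a+b\le J}e^{(a\Lambda+b\bar\Lambda)t}g_{ab},\qquad g_{10}=\bar g_{01}=g_0,\]
with residual $O(e^{(J+1)\sigma t})$. Indeed, $a\Lambda+b\bar\Lambda-\cL$ is invertible for $a+b\ge2$. On each angular mode, its inverse preserves smoothness and support in $\supp\nabla\bar\omega$.

Let $\zeta=\omega-\omega^J$ and $b(t)=\langle g_*,\zeta\rangle=O(e^{2\sigma t})$. We use Lemma~\ref{lin} with $w=v-\bar u$ and $t_0\to-\infty$, and we test the equation with $g_*$. For very negative $t$ this gives
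\[\|\zeta\|\lesssim|b|^*+e^{(J+1)\sigma t},\qquad|b'-\Lambda b|\lesssim e^{\sigma t}\|\zeta\|+e^{(J+1)\sigma t}.\]
Iterating, $\|\zeta\|=O(e^{(J+1)\sigma t})$. So for two escaping solutions, $E=\|v^1-v^2\|_2^2$ decays faster than any exponential as $t\to-\infty$.

By interpolation and transport, $\|\omega-\bar\omega\|_p\lesssim e^{ct}$ for some $c>0$, uniformly in $p\ge2$. Yudovich's estimate \cite{Y} therefore reads $E'\lesssim E(1+e^{ct}\log(1/E))$. For very negative $t$ and $t_0<t$, it gives $\log(1/E(t))\ge c'\log(1/E(t_0))-C|t_0|$. Letting $t_0\to-\infty$ yields $E(t)=0$, and Yudovich's theorem extends this to all $t$.

Let $Q(t)=\int(v_1+iv_2)^2dx$ for $\Theta=0$. Energy conservation makes $\sT^\Theta$ bounded and traceless. Hence $\sT_{11}^\Theta=\frac12\re(e^{-i\Theta}Q)$. Linearizing the identity $-\int(x_1+ix_2)^2v\cdot\nabla\omega=2iQ$ at $\bar\omega$, we find
\[Q=c_0e^{\bar\Lambda t}+O(e^{2\sigma t}),\qquad c_0=-i\pi\bar\Lambda\int_0^\infty r^3\,\overline{g_0(r)}\,dr .\]
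If $c_0$ were zero, the stream function of $g_0$ would vanish for $r\ge2$. It solves a second order linear ODE, so it would vanish identically. Thus $c_0\ne0$.

With $\kappa=1/R$ we have $l_1=\frac14\int e^{-\kappa\Lambda t}Q$ and $l_2=\frac14\int e^{-\kappa\Lambda t}\bar Q$. As $\kappa\uparrow1$, $l_2$ has a pole, while $l_1$ stays bounded because $\im\Lambda\neq0$. So $|l_1|^2-|l_2|^2$ is a nonzero real-analytic function of $\kappa\in(0,1)$.
\end{proof}

\subsection{The compressible vortex and its adjoint mode}\label{s33}
For small $\mu>0$ define $\bar\vr=\bar\vr_\mu(r)$ by $\bar\vr^{\gamma-2}\bar\vr'=\mu^2r\Omega^2$, with $\bar\vr=1$ for $r\ge2$. Then $\bar U=(\bar\vr,\bar\vr\bar u)$ is stationary for the Euler system with pressure $\mu^{-2}p$. Our convention is $(\nabla u)_{il}=\partial_iu^l$.

\begin{Lemma}\label{adj}
There are $\Lambda_\mu\to\Lambda$ and smooth $(\psi,\phi)$, with polar components proportional to $e^{-2i\theta}$, such that
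\begin{equation}\label{adjeq}
\Lambda_\mu\phi=\nabla\psi+(\bar u\cdot\nabla)\phi-(\nabla\bar u)\phi,\qquad\mu^2(\Lambda_\mu\psi-\bar u\cdot\nabla\psi)=\bar\vr^{\gamma-2}\Div(\bar\vr\phi).
\end{equation}
They are bounded in $H^4$, and $\phi\to-\nabla^\perp g_*$ in $L^2$ as $\mu\to0$. For $r\ge2$ we have $\psi=C_\mu\mu^2K_2(\mu\Lambda_\mu r)e^{-2i\theta}$, where $K_2$ is the modified Bessel function and $C_\mu$ has a nonzero limit.
\end{Lemma}
\begin{proof}
Replace $\Lambda_\mu$ by a parameter $z$ near $\Lambda$, and put $\tilde z=z+2i\Omega\ne0$. The system becomes
\[\tilde z\phi_r=\psi'-\bar\omega\phi_\theta,\qquad\tilde z\phi_\theta=-2i\psi/r+2\Omega\phi_r,\qquad\mu^2\tilde z\,r\psi=\bar\vr^{\gamma-2}\big((r\bar\vr\phi_r)'-2i\bar\vr\phi_\theta\big).\]
This is a first order system for $(\psi,r\phi_r)$. The origin is a regular singular point with exponents $\pm2$, and the coefficients there are analytic in $r^2$. The solution with exponent $2$ begins with $\psi=zr^2/2$, $\phi_r=r$, $\phi_\theta=-ir$. It therefore defines a smooth field, which depends analytically on $(z,\mu)$.

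Let $\mathcal W(z,\mu)$ be the Wronskian at $r=2$ of this $\psi$ and $\frac12(\mu z)^2K_2(\mu zr)$. The latter function tends to $r^{-2}$ as $\mu\to0$. For $\mu=0$, write $\phi=-\nabla^\perp g$ and test \eqref{adjeq} with solenoidal fields. This shows that $\mathcal W(z,0)=0$ exactly when $\cL^T$ has an eigenfunction of mode $-2$ for $z$. So $\Lambda$ is an isolated zero, and Hurwitz's theorem provides $\Lambda_\mu$.

After normalization the solutions converge locally smoothly. The limit of $C_\mu$ is nonzero by ODE uniqueness. The uniform bounds $|\nabla^j\psi|\lesssim r^{-2-j}$ for $r\ge2$ give the global statements.
\end{proof}

Given $(\vr,u)$, let $w=u-\bar u$ and $p(\vr|\bar\vr)=p(\vr)-p(\bar\vr)-p'(\bar\vr)(\vr-\bar\vr)$. With $\Phi=(\psi-\phi\cdot\bar u,\phi)$, define
\begin{equation}\label{alpha}
\alpha=\int\Phi\cdot(U-\bar U)=\int\psi(\vr-\bar\vr)+\vr\,\phi\cdot w,\qquad J=\int\nabla\phi:\big(\vr\,w\otimes w+\mu^{-2}p(\vr|\bar\vr)\mathbb I\big).
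\end{equation}
The momentum equation can be written as
\[\partial_t(\vr w)+\Div(\vr u\otimes w)+\vr(w\cdot\nabla)\bar u+\mu^{-2}\big[\nabla p(\vr|\bar\vr)+\bar\vr\nabla(\bar\vr^{\gamma-2}(\vr-\bar\vr))\big]=0 .\]
Together with \eqref{adjeq}, this shows that exact solutions satisfy $\alpha'=\Lambda_\mu\alpha+J$.

\subsection{The chain of vortices}
Let $B$ be large. For $k\ge k_0$ and parameters $s_k\in[e^{-k^2},1]$, put
\begin{equation}\label{par}
d_k=B^{-2k},\qquad x_k=d_ke_1,\qquad M_k=B^{3k},\qquad r_k=s_ke^{-B^k},\qquad\mu_k=r_kM_k .
\end{equation}
\emph{Vortex $k$} is the flow $\vr=\bar\vr_{\mu_k}((x-x_k)/r_k)$, $u=\mu_k\bar u((x-x_k)/r_k)$. The datum $U_0$ equals vortex $k$ in $B(x_k,2r_k)$ for each $k\ge k_0$, and equals $U_\infty$ elsewhere. It is stationary and $\|\nabla U_0\|_p\lesssim\sum_kM_kr_k^{2/p}<\infty$. This proves item 1 of Theorem~\ref{main}.

Let $h_n$ be the dyadic number in $(\frac12,1]\,e^{-(2B-1)B^n}$. Then
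\[h_n=r_{n+1}^2\,r_n^{-1+o(1)}.\]
On this mesh the vortices $j\le n$ have huge Reynolds numbers. Vortex $n+1$ is resolved but diffuses almost at once, and the others are far below the grid scale.

\emph{Conventions.} We choose $B$ first and then $k_0$. Constants in $\lesssim$ may depend on $B$. We write $X\preceq_kY$ if $X\le r_k^{-C}Y$ with an exponent $C$ that is \emph{independent of $B$}. Constants and powers of $M_k$ are absorbed in this notation. For large $B$, such a loss is beaten by any fixed positive power of $r_{k+1}$. A quantity is $o(1)$ if it tends to zero as $k\to\infty$. All estimates are uniform in $n\ge k$ and in $(s_j)$.

\section{Consistency of the Numerical Scheme}\label{cons}
In this section and the next, $k_0\le k\le n$, $h=h_n$, and $\preceq$ means $\preceq_n$. Let $U_h^k$ solve the scheme on the infinite planar lattice, with the datum made of the vortices $j\ge k$.

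\begin{Lemma}\label{dod}
There is $c_*=c_*(\gamma,\lambda)\ge1$ with the following property. Suppose two lattice solutions stay within $1/2$ of $U_\infty$ and agree initially outside a set $S$. Then their difference at $(t,x)$ is at most $C\exp((c_*t-\operatorname{dist}(x,S))/h)$.
\end{Lemma}
\begin{proof}
The scheme couples nearest neighbours with Lipschitz constant $O(1/h)$. Apply Gronwall's lemma in the supremum norm with truncations of the weight $\exp(\operatorname{dist}(x,S)/h)$.
\end{proof}

Set $T=1/(8c_*)$, and let $\delta$ denote forward difference quotients. We work on a subinterval $[0,t_1]$ of $[0,T]$ on which
\begin{equation}\label{H}
|U_h^k-U_\infty|\le\tfrac12,\qquad\|\delta U^k_h\|_{2,\infty}\le r_n^{-1}.
\end{equation}
Choose $\kappa$ real with $\hat\kappa\in C_c^\infty((-\pi,\pi)^2)$ equal to $1$ near $0$. With $x_K$ the cell centres, define the \emph{interpolant}
\[U=\mathcal IU_h^k=\sum_KU_K\,\kappa((x-x_K)/h).\]
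Remainders written $O(h^{100})$ are understood together with their space-time derivatives up to a fixed order independent of $B$. We omit them after the next lemma.

\begin{Lemma}\label{interp}
Assume \eqref{H}.
\begin{enumerate}
\item $U(x_K)=U_K+O(h^{100})$, and $U-U_\infty=O(h^{100}|x|^{-10})$ for $|x|\ge1/2$. Up to $O(h^{100})$, $U(0)$ is the moving average of the vortices $k,\dots,n+1$ over squares of side $h$.
\item There are finitely many constants $c_j,c_j'$ such that
\begin{equation}\label{mod}
\partial_tU+\Div\ff(U)=\nu\Delta U+\Div F,\qquad F_i=-\frac{h^2}6\partial_i^2\ff_i(U)+\sum_{j\ge3}h^j\partial_i^j\big(c_j\ff_i(U)+c_j'U\big)+O(h^{100}).
\end{equation}
\item Let $G$ be a differential polynomial in $U$ and the vortices $j\le n+1$, with smooth coefficients and vanishing at $U_\infty$. For fixed $l\ge0$ and $2\le p\le p'\le\infty$,
\begin{equation}\label{bern}
\|\nabla^lG\|_{p'}\preceq h^{-l/2-1/p+1/p'}\|G\|_p+h^{100}.
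\end{equation}
\end{enumerate}
\end{Lemma}
\begin{proof}
Apply $\delta^m$ to the scheme and test with $S(U_h)\delta^mU_h$, where $S$ is the Hessian of the energy. The matrices $S\ff_i'$ are symmetric and central differences are skew. The lattice Moser inequalities then give, for some $E_m\simeq\|\delta^mU_h\|_2^2$,
\[E_m'+c\nu\|\delta^{m+1}U_h\|_2^2\lesssim r_n^{-1}E_m .\]
Let $N=h^{-1/2}r_n^{-1}$. We have $r_j^{-1}\le N$ for $j\le n+1$, and $r_{n+2}\le h^{B/2}$. Hence $E_m(0)\lesssim N^{2m}$ for $m\le B/4$. Interpolating between $\delta U_h$ and $\delta^{m+1}U_h$, we obtain $\|\delta^mU_h\|_2\lesssim N^m$ for these $m$. By the scheme, a time derivative also costs a factor $N$.

The operator $\mathcal I$ commutes with lattice shifts and is accurate to every order. Since $hN\le h^{2/5}$, all interpolation errors are $O(h^{B/10-C})$. This includes $\mathcal I\ff(U_h)-\ff(\mathcal IU_h)$. Lemma~\ref{dod} and Taylor's formula now give items 1 and 2.

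For item 3, note that $\|G\|_{H^m}\lesssim N^{m+C}$ with $m=\lfloor B/8\rfloor$. Split $G$ at frequency $Nh^{-C'/m}\preceq h^{-1/2}$, and apply Bernstein's inequality to the low part.
\end{proof}

\section{Stability of the Numerical Scheme}\label{stab}
For the interpolant, set
\begin{gather*}
c=\vr^{(\gamma-1)/2},\qquad q=\frac{2(c-1)}{\gamma-1},\qquad Z=(q,u),\qquad D=\partial_t+u\cdot\nabla,\\
A=\nabla u,\qquad d=\Div u,\qquad\omega=\curl u,\qquad\Xi=\curl Du .
\end{gather*}
Rough planar flows tend to be smooth along particle paths \cite{Ch}. This suggests the norm
\[\cN=\sum_{j\le3}\|D^jZ\|_2+\|\nabla Z\|_{2,24}+\|\nabla DZ\|_{2,8}+\|\nabla D^2Z\|_2+\|D\Xi\|_{2,4}+h^{1/10}.\]
For $k\le j\le n+1$, let $X_j(t)$ be the particle path from $x_j$, and put $\hat r_j=r_{\min(j,n)}$ and $\ell_j=\hat r_jM_j^2$. We call $B(X_j,\ell_j)$ the $j$-th \emph{core}.

\begin{Proposition}\label{apriori}
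The solution $U_h^k$ exists on $[0,T]$ and satisfies \eqref{H}. Moreover:
\begin{enumerate}
\item $\|Z\|_\infty+\|\nabla q\|_\infty+\|d\|_\infty+\|\nabla d\|_{2,8}\lesssim\cN=o(1)$.
\item There are functions $\omega_j$ of mean zero, supported in $B(X_j,2\ell_j)$, such that
\[\Big\|\omega-\sum_j\omega_j\Big\|_{1,\infty}+\|\partial_t\omega_j+\Div(u\omega_j)-\nu\Delta\omega_j\|_{1,\infty}\preceq h^{1/2},\qquad\|\omega_j\|_p\lesssim M_jr_j^{2/p}+r_n^{-C}h^{1/2}\]
for $1\le p\le\infty$. We write $v_j=\BS\omega_j$.
\item The functions $\nu\Delta U+\Div F$ and $(D-\nu\Delta)(\omega/\vr)$ are $\preceq h^{1/2}$ in $L^2\cap L^\infty$, and $\preceq h(1+\|\nabla\omega\|_2)$ in $L^2$.
\end{enumerate}
\end{Proposition}

The proof is a continuity argument and takes up this section. Let $X_\infty$ be the particle path from the origin, and let $\delta_0$ be small. Besides \eqref{H}, we assume
\begin{equation}\label{boot}
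\cN\le\delta_0,\qquad|X_j-X_\infty-x_j|\le d_j/10,\qquad|\omega|\le h^{2/5}\ \text{ outside the cores}.
\end{equation}

\subsection{Material derivatives of the truncation error}
Define symmetric matrices $\cA_i$ by $\cA\cdot\nabla Z=(\Div u,\nabla q)$. Then \eqref{mod} becomes
\begin{equation}\label{Z}
DZ+c\,\cA\cdot\nabla Z=f:=\nu\Delta Z+g .
\end{equation}
Here $g$ is a combination of $\nu\nabla Z\star\nabla Z$ and $\Div F$, with coefficients smooth in $Z$.

Let $G$ be a smooth function of $Z$ and let $j\le3$. Since $[D,\nabla]=-A\nabla$, the commutator $[D^j,\nabla^l]G$ is a sum of products of factors $\nabla^{l_i}D^{j_i}(G,u)$. In each product $l_i\ge1$, $\sum(l_i-1)=l-1$ and $\sum j_i\le j-1$. By \eqref{bern}, each factor is $\preceq h^{-(l_i-1)/2}$ in $L^p$ for $2\le p\le4/j_i$. H\"older's inequality now gives, for $j\le2$ and $2\le p\le4/j$,
\begin{equation}\label{err}
\|D^jg\|_p\preceq h,\qquad\|D^jf\|_p\preceq h^{1/2},\qquad\|D^3f-\nu\Delta D^3Z\|_2\preceq h^{1/2}.
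\end{equation}
By \eqref{bern}, a term that is $\preceq h^{1/2}$ in $L^2$ is at most $h^{1/10}\le\cN$ in $L^2\cap L^8$.

The momentum part of \eqref{Z} gives $\|\nabla^2q\|_2\preceq1$. So the first component of $f$ is $\preceq h$ in $L^2$. Using \eqref{Z} again,
\begin{equation}\label{d}
\|\nabla q\|_\infty+\|d\|_\infty+\|\nabla d\|_{2,8}\lesssim\cN,\qquad\|\nabla Dd\|_2\preceq1,\qquad\|\nabla^2U\|_2\preceq1+\|\nabla\omega\|_2 .
\end{equation}
Let $\curl g$ denote the curl of the velocity part of $g$. The vorticity equation is
\begin{equation}\label{om}
\Xi=D\omega+\omega d=\nu\Delta\omega+\curl g,\qquad\|\curl g\|_{2,\infty}\preceq h^{1/2}.
\end{equation}
The quantities in item 3 are bounded pointwise by sums of $\nu(1+|\nabla U|)(|\nabla^2U|+|\nabla U|^2)$, $(1+|\nabla U|)|\Div F|$ and $|\nabla\Div F|$. So item 3 follows from \eqref{bern} and \eqref{d}.

\subsection{Confinement of the vorticity}
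Let $\chi_j$ be a cutoff moving with $X_j$, equal to $1$ on the $j$-th core and supported in $B(X_j,2\ell_j)$. Put $\omega_j=\chi_j(\omega-c_j(t))$, where $c_j$ makes the mean zero. By \eqref{boot} and \eqref{om}, $|c_j|+|c_j'|\preceq h^{2/5}$, and item 2 holds with $h^{2/5}$ in place of $h^{1/2}$. In particular,
\[\|\omega_j\|_p\lesssim M_j\hat r_j^{2/p},\qquad\|v_j\|_\infty\lesssim\hat r_jM_j,\qquad|\nabla v_j(x)|\lesssim\frac{M_j\hat r_j^2}{|x-X_j|^2}\quad\text{for }|x-X_j|\ge3\ell_j .\]
The divergence and curl of $u-\sum v_j$ are $O(\cN)$ in $L^2\cap C^{1/4}$. Its gradient is therefore $O(\cN)$ in $L^\infty$. For $|x-X_j|\le2d_j$ we conclude that
\begin{equation}\label{lip}
|u(x)-u(X_j)|\lesssim(\delta_0+o(1))|x-X_j|+\hat r_jM_j .
\end{equation}
Taking $x=X_\infty$ improves the second assumption in \eqref{boot}.

Now represent $\omega(t,x)$ by the Feynman--Kac formula for \eqref{om}. Outside an event of probability $O(\exp(-ch^{-1/3}))$, the Brownian part of the backward path stays below $h^{1/3}$. If such a path ends in $B(x_j,2r_j)$, then \eqref{lip} and Gronwall's lemma give $|x-X_j(t)|\lesssim\hat r_jM_j\ll\ell_j$. Hence $|\omega|\preceq h^{1/2}$ outside the cores. This improves the third assumption and proves item 2.

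\subsection{The viscous terms}
We need bounds for $\Xi$ and $D\Xi$ with no loss in $h$. We have $[D,\Delta]G=\Div(A\star\nabla G)+\nabla d\cdot\nabla G$, and similarly $[D,\Div]G=\Div(A\star G)+\nabla d\cdot G$. Applying $D$ to \eqref{om} once and twice yields
\begin{align*}
(D-\nu\Delta)\Xi&=\nu\Div(A\star\nabla\omega)+e_1,\\
(D-\nu\Delta)D\Xi&=\nu\Div\big(A\star\nabla\Xi+(\nabla Du+A\star A)\star\nabla A\big)+e_2,
\end{align*}
where
\[e_1=\nu\nabla\omega\star\nabla d-\nu\omega\Delta d+D\curl g,\qquad e_2=De_1+\nu\nabla d\star(\nabla\Xi+A\star\nabla\omega).\]
By \eqref{bern}, \eqref{err} and \eqref{d}, both $e_1$ and $e_2$ are $\preceq h^{1/2}$ in $L^2$.

From \eqref{om}, $\nu\|\nabla^2\omega\|_{2,8}\lesssim\cN$. By (T3), $\sqrt\nu\|\nabla\omega\|_{2,12}\lesssim\cN$, and so $\sqrt\nu\|\nabla A\|_{2,8}\lesssim\cN$. The first equation then gives $\nu\|\Delta\Xi\|_{2,4}\lesssim\cN$, and (T3) gives $\sqrt\nu\|\nabla\Xi\|_{2,16/3}\lesssim\cN$. With these bounds, (T4) and H\"older's inequality give
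\begin{equation}\label{visc}
\ddt\Big(\|\omega\|_2^2+\|\omega\|_{24}^2+\|\Xi\|_2^2+\|\Xi\|_8^2+\|D\Xi\|_2^2+\|D\Xi\|_4^2\Big)\lesssim\cN^2 .
\end{equation}

\subsection{The system for the third material derivative}
Let $Y=(y_0,y)$, where $y_0=D^3q$ and $y=D^3u-\frac12(D^2u\cdot\nabla)u$. Commuting $D$ with $\nabla$, we find
\[\|D^2\nabla Z-\nabla D^2Z\|_{2,4}\lesssim\cN^2,\qquad\|D^3\nabla Z-\nabla D^3Z+3A\nabla D^2Z+(\nabla D^2u)\nabla Z\|_2\lesssim\cN^2 .\]
Apply $D^2$ to \eqref{Z}. Up to $O(\cN)$ in $L^2\cap L^4$, we obtain $y=-\nabla(cD^2q)$ and $\Div(cD^2u)=-y_0$. The bound on $D\Xi$ gives $\curl(cD^2u)=0$ in the same sense. Therefore
\begin{equation}\label{constr}
\|y-\Pi y\|_{2,4}+\|y+c\nabla D^2q\|_{2,4}+\|c\nabla D^2u+\Pi y_0\|_{2,4}\lesssim\cN .
\end{equation}

Next apply $D^3$. Apart from viscosity, the only commutators not bounded by $\cN$ in $L^2$ are $4c\tr(A\nabla D^2u)$ in the first equation and $3cA\nabla D^2q$ in the second. Modulo $O(\cN)$ in $L^2$, the field $(D^2u\cdot\nabla)u$ has divergence $\tr(A\nabla D^2u)$ and material derivative $A^Ty$. Its gradient is $O(\nu^{-1/2}\cN)$ in $L^2$. Hence
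\begin{equation}\label{Y}
(D-\nu\Delta)Y+c\,\cA\cdot\nabla Y=\cV Y+F_1+\sqrt\nu\Div F_2,\qquad\cV Y=-\big(\tfrac72A:\Pi y_0,\ (3A+\tfrac12A^T)y\big),
\end{equation}
with $\|F_1\|_2+\|F_2\|_2\lesssim\cN$. The Doppler term $\cV$ contains the unbounded coefficient $A$, so it has to be cancelled.

\subsection{The boost}
\begin{Lemma}\label{gauge}
There is $\Gamma=(\Gamma_0,\Gamma')$, with values in $\R\times\R^2$ and equal to $(1,0)$ outside a bounded set, such that $\Gamma=(1,0)+o(1)$ uniformly and
\[|D\Gamma|+|\omega\Gamma'|+|c\nabla\Gamma'-\Gamma_0A|+|c\nabla\Gamma_0-A^T\Gamma'|\lesssim1 .\]
In particular, $\Gamma$ is bounded in $C^{1/2}$ and $\|\nabla\Gamma\|_\infty\preceq1$.
\end{Lemma}
\begin{proof}
We integrate in the mollification scale, in the manner of the caloric gauge \cite{Tao}. For $e\in\R^2$ put $\mathfrak b(e)\Gamma=(e\cdot\Gamma',\Gamma_0e)$. Fix $j$, and let $v^s$ be the radial mollification of $v_j$ at scale $s$. By the mean value property, $\partial_sv^s=\omega_j*\kappa_s$, where $\kappa_s=s^{-2}\kappa_1(\cdot/s)$ and $\kappa_1\in C_c^\infty(\bar B_1)$. Thus
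\[|\partial_sv^s|+|\nabla v^s|\lesssim s^{-1/3}\|\omega_j\|_6\lesssim s^{-1/3}M_j\hat r_j^{1/3}.\]
The equation for $\omega_j$ gives
\[D\partial_sv^s(x)=\int(u(x)-u(x'))\cdot\nabla\kappa_s(x-x')\,\omega_j(x')\,dx'+\big(\nu\Delta\omega_j+O(h^{1/3})\big)*\kappa_s .\]
This is $O(s^{-2/3})$, because $u$ is bounded in $C^{2/3}$ and $\|\nu\Delta\omega_j\|_6\lesssim\cN$.

At each $(t,x)$, solve $\partial_s\Gamma^s=c^{-1}\mathfrak b(\partial_sv^s)\Gamma^s$ from $s=\hat r_j^{1/2}$, where $\Gamma^s=(1,0)$, down to $s=0$. Then $|\Gamma^s-(1,0)|\lesssim M_j\hat r_j^{1/3}$ and $|D\Gamma^s|\lesssim1$. The defect $E_i=c\,\partial_i\Gamma^s-\mathfrak b(\partial_iv^s)\Gamma^s$ starts at size $O(M_j\hat r_j^{1/6})$ and satisfies
\[c\,\partial_sE_i=\mathfrak b(\partial_sv^s)E_i+[\mathfrak b(\partial_sv^s),\mathfrak b(\partial_iv^s)]\Gamma^s-\partial_ic\,\mathfrak b(\partial_sv^s)\Gamma^s .\]
The source is $O(s^{-2/3})$, so $E_i$ is bounded at $s=0$.

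The value at $s=0$ equals $(1,0)$ outside $B(X_j,2\hat r_j^{1/2})$. These balls are disjoint, so the values patch together to a single $\Gamma$. We have $A=\nabla v_j+O(1)$ in the $j$-th ball, and $A=O(1)$ outside the balls. Finally $|\omega\Gamma'|\lesssim M_j^2\hat r_j^{1/3}$, which also lets us replace $A\Gamma'$ by $A^T\Gamma'$.
\end{proof}

\subsection{Energy estimate}
Let $\nn_l=\sum_i\Pi_{li}\cA_i$. These matrix multipliers commute with each other and with $\cA\cdot\nabla$. At frequency $\xi$, the matrix $\cA\cdot\xi$ has the two \emph{acoustic} eigenvectors $(1,n)$, $n=\pm\xi/|\xi|$. On them $\nn_l$ acts as $n_l$, and it annihilates the third eigenvector $(0,\xi^\perp)$. Let $\mathcal P$ be the projection on the acoustic vectors. By \eqref{constr}, $\|Y-\mathcal PY\|_3\lesssim\cN$. Define
\[(\Gamma_0+\Gamma'\cdot n)^7=\sum_\beta\sa_\beta n^\beta,\qquad\mathcal E=\sum_\beta\int\sa_\beta\,Y\cdot\nn^\beta Y=(1+o(1))\|Y\|_2^2 .\]

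\begin{Lemma}\label{energy}
$\mathcal E'\lesssim\cN^2$.
\end{Lemma}
\begin{proof}
Apply $\nn^\beta$ to \eqref{Y}. The commutator with $c$ is controlled by (T1). The viscous terms and $F_2$ contribute at most $-\nu\|\nabla Y\|_2^2+C\cN^2$, since $\nu\|\nabla\Gamma\|_\infty^2\le1$. Thus
\begin{equation}\label{E1}
\mathcal E'\le C\cN^2+\sum_\beta\int c\,\partial_i\sa_\beta\,\cA_iY\cdot\nn^\beta Y+\sa_\beta\big(\cV Y\cdot\nn^\beta Y+Y\cdot\nn^\beta\cV Y+Y\cdot[u\cdot\nabla,\nn^\beta]Y\big).
\end{equation}
By Lemma~\ref{gauge}, we may replace $c\nabla\Gamma'$ by $\Gamma_0A$ and $c\nabla\Gamma_0$ by $A^T\Gamma'$. The terms without a factor $\Gamma'$ then add up to
\[7\int\Gamma_0^7\,A:\big(y\otimes\Pi y+y_0\Pi y_0\big)-7\int\Gamma_0^7\,A:\big(y\otimes y+y_0\Pi y_0\big).\]
This is $O(\cN^2)$ by \eqref{constr}.

Every other term carries a monomial $\sa$ in $\Gamma$ of positive degree in $\Gamma'$, so $\sa\omega$ is bounded. Write $A=\mathcal T\omega+\mathcal T'd$. Then
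\[\sa A=\mathcal T(\sa\omega)+[\sa,\mathcal T]\omega+\sa\mathcal T'd\]
is bounded in $BMO$, by (T2) and \eqref{d}. For every multiplier $\mathcal T$, (T1) and (T2) now give
\begin{equation}\label{freeze}
\|\sa\mathcal T(AG)-\sa A\,\mathcal TG\|_2+\|[\mathcal T,\sa A]G\|_2\lesssim\|G\|_2 .
\end{equation}
In the presence of $\sa$, we may therefore move $A$ through multipliers as if it were constant.

This also applies to the last term in \eqref{E1}. For the solenoidal field $H=\nabla\Delta^{-1}\partial_mG-Ge_m$, a direct computation gives
\[[u\cdot\nabla,\Pi_{im}]G=-A_{il}\Pi_{lm}G+\Pi_{ij}(A_{jl}\Pi_{lm}G)+\Pi_{il}(A_{jl}H_j)-\partial_i\Delta^{-1}(H\cdot\nabla d).\]
The final term is $O(\|G\|_2)$ in $L^4$, which suffices because $\sa$ has bounded support. For constant $A$, the other terms form the commutator with a linear vector field. Its symbol is the derivative of the symbol of $\Pi_{im}$ along $\dot\xi=-A\xi$. By Leibniz' rule the same holds for $\nn^\beta$.

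Up to $O(\cN^2)$, we are left with a sum of terms $\int\sa A_{il}\,Y\cdot\mathcal TY$. By \eqref{freeze} and the $L^3$ bound on $Y-\mathcal PY$, each $\mathcal T$ may be replaced by $\mathcal P\mathcal T\mathcal P$. We compute these symbols. Between the normalized acoustic vectors with directions $n'$ and $n$, the entry of $\cA_i$ is $(n_i+n_i')/2$. The entry of $\cV$ is $-\frac74(n+n')\cdot An$. Both vanish for $n'=-n$. Along $\dot\xi=-A\xi$ we have $\dot n=-An+(n\cdot An)n$, and $\mathcal P(0,\dot n)=0$.

So the total symbol in \eqref{E1} is diagonal. With $\mathsf w=\Gamma_0+\Gamma'\cdot n$, its entries are
\[7\mathsf w^6\big[\Gamma'\cdot An+\Gamma_0\,n\cdot An+\Gamma'\cdot\dot n-(n\cdot An)\mathsf w\big]=0 .\]
This is a polynomial identity in $\Gamma$ and $A$. Hence the coefficient of each $\sa A_{il}$ vanishes.
\end{proof}

\subsection{Conclusion of the proof of Proposition~\ref{apriori}}
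Equation \eqref{Z} and div--curl estimates give, up to $O(\cN^2+h^{1/10})$,
\begin{gather*}
\|\nabla D^2Z\|_2\lesssim\|Y\|_2+\|D\Xi\|_2,\qquad\|\nabla DZ\|_{2,8}\lesssim\|D^2Z\|_{H^1}+\|\Xi\|_{2,8},\\
\|\nabla Z\|_{2,24}\lesssim\|DZ\|_{H^1}+\|\omega\|_{2,24}.
\end{gather*}
Thus $\cN^2$ is comparable to $\mathcal E+\sum_{j\le2}\|D^jZ\|_2^2+h^{1/5}$ plus the sum in \eqref{visc}. Gronwall's lemma gives $\cN(t)\lesssim\cN(0)$.

It remains to estimate $\cN(0)$. On a vortex $j\le n$, the time derivatives at $t=0$ are $\preceq h$ by stationarity, and $u\cdot\nabla$ costs a factor $M_j$. Its contribution is $O(M_j^4r_j^{1/12})$.

On vortex $n+1$, put $s=r_{n+1}$. Then $h\preceq s^2$, $|m|\preceq s$ and $|\vr-1|\preceq s^2$, and each space derivative costs $s^{-1}$. Also $\Div m=0$, and the momentum flux is divergence free up to a relative error $\preceq(h/s)^2$. From \eqref{mod} we obtain in turn
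\[|\partial_t\vr|+|\Div\partial_tm|\preceq s^2,\qquad|\partial_tm|+|\partial_t^2U|\preceq s,\qquad|\partial_t^3U|\preceq1 .\]
This vortex contributes $\preceq s^{1/12}$. Hence $\cN=o(1)$.

Finally, the logarithmic Sobolev inequality gives $\|\nabla U\|_\infty\lesssim M_{n+1}\log(1/h)\ll r_n^{-1}$. So \eqref{H} and \eqref{boot} hold initially and are strictly improved, which completes the proof.\qed

\section{The Discrete Cascade}\label{casc}
\subsection{One step of the cascade}
Let $k_0\le k\le n$, and let $U$ be the interpolant of $U^k_{h_n}$. From now on $\preceq$ means $\preceq_k$, and
\[r=r_k,\quad\mu=\mu_k,\quad\Lambda_k=\Lambda_\mu,\quad\sigma_k=\re\Lambda_k,\quad\ep=r_{k+1}/r_k=r^{B-1+o(1)},\quad R=B^3 .\]
We measure length from $x_k$ in units of $r$, time in units of $1/M_k$, and velocity in units of $\mu$. This changes norms only by powers of $r$, and we keep the letters $\nu$ and $F$. Vortex $k$ becomes $\bar U$. Vortex $k+1$ has velocity $R\ep\bar u((x-X)/\ep)$, where $X=-Le_1$ and $\mu L=(1-B^{-2})B^k$.

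The asymptotics of $K_2$ give
\begin{equation}\label{kappa}
\nabla\phi(X)=\kappa_k(e_1\otimes e_1+o(1)),\qquad\kappa_k:=\mu^2\Lambda_k\psi(X),\qquad r^5\le|\kappa_k|\le r .
\end{equation}
The vortices $k$ and $k+1$ together form an exact stationary solution, for which $0=\Lambda_k\alpha+J$. Its value of $\alpha$ is therefore
\begin{equation}\label{abar}
\alpha_{\rm st}=-\Lambda_k^{-1}R^2\ep^4\,\nabla\phi(X):\int\bar u\otimes\bar u+O(\ep^5).
\end{equation}

Let $\chi$ be a radial cutoff, equal to $1$ on $B_{L/4}$ and supported in $B_{L/2}$. Put $\vr'=\vr-\bar\vr$, $\bar\varpi=\bar\omega/\bar\vr$, and
\[z=\chi\omega/\vr-\bar\varpi,\qquad E=\|w\|_2^2+\mu^{-2}\|\vr'\|_2^2,\qquad\sA=E^{1/2}+\|z\|,\qquad\sT_k=\int(v_k\otimes v_k-\bar u\otimes\bar u).\]
We consider only times $t\le26B^{k+1}$ up to which $E\lesssim1$. Proposition~\ref{apriori} bounds $w$ in $W^{1,4}$ on unit balls, so $\|w\|_\infty\lesssim E^{1/6}$. Consequently the cores stay away from $\supp\nabla\chi$.

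Let $E_{\rm rel}\simeq E$ be the relative energy with respect to $\bar U$. We have
\begin{align}
(D-\nu\Delta)z&=-w\cdot\nabla\bar\varpi+e+\sqrt\nu\Div e',\label{z}\\
E_{\rm rel}'&=-\int\vr\,\nabla\bar u:w\otimes w+O(e''E^{1/2}),\label{rel}\\
\ddt\Big(E_{\rm rel}+\int\vr'\bar u\cdot w\Big)&=-\int\vr\bar\vr\,z\,\bar u^\perp\cdot w+O(e''E^{1/2}),\label{pseudo}\\
\alpha'&=\Lambda_k\alpha+J+\nu\int\Delta\Phi\cdot(U-\bar U)-\int\nabla\Phi:F .\label{al}
\end{align}
Here $e''\preceq\|\nu\Delta U+\Div F\|_2$, $e'=-2\sqrt\nu(\omega/\vr)\nabla\chi$, and
\[e=\chi(D-\nu\Delta)(\omega/\vr)+\nu\Delta\bar\varpi+(\omega/\vr)(w\cdot\nabla\chi+\nu\Delta\chi).\]
To see \eqref{pseudo}, let $\bar b$ be the Bernoulli function of the vortex, so that $\nabla\bar b=-\bar\omega\bar u^\perp$. Up to a constant, the bracket is the total energy minus $\int(\bar\vr\bar u\cdot u+\bar b\vr)$. For exact solutions, the derivative of this integral is $\int(\bar\vr\omega-\vr\bar\omega)\bar u^\perp\cdot u$. In \eqref{al} we used that $\Delta\Phi$ is orthogonal to rotation invariant fields.

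We now bound the errors $\|e\|$, $\|e'\|$, $e''$ and $\|\nu\nabla U+F\|_2$, using Proposition~\ref{apriori}.
\begin{itemize}
\item If $k<n$, they are $\preceq_nh^{1/2}$, hence at most $\ep^{100}$. So are the last two terms of \eqref{al}, and so is $e+\sqrt\nu\Div e'$ in $L^2\cap L^\infty$.
\item If $k=n$, then $h\preceq\ep^2\preceq h$ and $\|\omega-\bar\omega\|_2\preceq\sA+h^{1/2}$. By \eqref{bern}, $\|\nabla\omega\|_2\preceq1+h^{-1/2}\sA$. So the errors are $\preceq h+h^{1/2}\sA$. After two integrations by parts in the leading term of $F$, the last two terms of \eqref{al} are $\preceq hE^{1/2}+h^2$.
\end{itemize}
Hence there is $C_1$, independent of $B$, such that with $e_0=r^{-C_1}\ep^2$ we have in both cases
\begin{equation}\label{e0}
\sA(0)\le e_0,\qquad\text{errors}\le e_0+o(1)\sA,\qquad|\alpha'-\Lambda_k\alpha|\lesssim E+e_0^2 .
\end{equation}
Put $t_*=10(2C_1+7)B^k$. Then
\begin{equation}\label{tstar}
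e^{t_*}\preceq1,\qquad e_0^2\,e^{-(\sigma_k-2\sigma')t_*}\le r^7\ep^4 .
\end{equation}

\begin{Definition}
Let $a_k=e^{-\Lambda_kt_*}\alpha(t_*)$. Vortex $k$ is \emph{triggered} if $|\alpha|\le e_0$ on $[0,t_*]$ and $r^6\ep^4\le|a_k|\le\ep^4$. Its escape time $\tau_k\in[B^{k+1},25B^{k+1}]$ and its phase $\Theta_k$ are then defined by
\[a_ke^{\Lambda_k\tau_k}=e^{i\Theta_k}.\]
\end{Definition}

\subsection{A triggered vortex escapes}
\begin{Proposition}\label{growth}
If vortex $k$ is triggered, then $|\sT_k(t)|\lesssim e^{\sigma'(t-\tau_k)}$ on $[0,\tau_k]$. If there are triggered vortices with $k\to\infty$, then escaping solutions exist, and for each fixed $S$,
\[\sup_{|t|\le S}|\sT_k(\tau_k+t)-\sT^{\Theta_k}(t)|=o(1).\]
\end{Proposition}
\begin{proof}
\emph{Step 1: $\alpha$ controls $\sA$.} We work while $\sA$ is below a small constant. Call a term \emph{small} if it is $O(e_0)+o(1)\sA$. Let $\xi=-\nabla\Delta^{-1}\vr'$. We have $\|\vr'\|_2\le\mu\sA$, and $\vr'$ is negligible outside $B_{1/r}$. So $\xi$ is small in $H^1(B_2)$. The continuity equation gives
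\[\Pi w=\partial_t\xi-\Pi\big((\vr-1)w+\vr'\bar u-\text{numerical mass flux error}\big),\]
and the last term is small in $L^2$.

The field $w-\Pi w-\BS(\chi\omega-\bar\omega)$ is harmonic in $B_{L/4}$, where its $L^2$ norm is $O(\sA\log L)$. It is therefore small on $B_2$. Also $\chi\omega-\bar\omega=\vr z+\vr'\bar\varpi$. Now set
\[\zeta=z+\xi\cdot\nabla\bar\varpi .\]
It differs from $z$ and from $\chi\omega-\bar\omega$ by small terms in $\cH$. The term $\partial_t\xi$ cancels in its equation. By \eqref{z}, $\zeta$ satisfies the equation of Lemma~\ref{lin} with small $g_1$ and $g_2$.

Since $\phi+\nabla^\perp(\chi g_*)\to0$ in $L^2$, the difference $\langle g_*,\zeta\rangle-\alpha$ is small. Finally, \eqref{pseudo} gives
\[(E^{1/2})^*\lesssim e_0e^{\sigma't}+\|z\|^*+o(1)\sA^* .\]
Combining this with Lemma~\ref{lin}, we get
\begin{equation}\label{detect}
\sA^*(t)\lesssim e_0e^{\sigma't}+|\alpha|^*(t).
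\end{equation}

\emph{Step 2: growth.} Suppose $|\alpha(s)|\le2|a_k|e^{\sigma_ks}$ on $[t_*,t]$. By \eqref{e0}, \eqref{tstar} and \eqref{detect},
\[|e^{-\Lambda_kt}\alpha(t)-a_k|\lesssim r^7\ep^4+|a_k|^2e^{\sigma_kt}\le|a_k|\big(r+e^{\sigma_k(t-\tau_k)}\big).\]
Moreover $e_0e^{\sigma'\tau_k}\le\ep$. So both continuity assumptions persist up to time $\tau_k-S_0$, for a constant $S_0$. For $-\tau_k\le t\le-S_0$ we obtain
\begin{equation}\label{gr}
\sA(\tau_k+t)\lesssim\ep e^{\sigma't}+e^{\sigma_kt},\qquad\alpha(\tau_k+t)=e^{i\Theta_k+\Lambda_kt}\big(1+O(r+e^{\sigma_kt})\big).
\end{equation}
On functions of mean zero, $\BS:\cH\to L^2$ is compact. Hence $|\sT_k|\lesssim\|\omega_k-\bar\omega\|\lesssim\sA+\ep^{1/2}$. Since $\ep^{1/2}\le e^{-\sigma'\tau_k}$, the first claim holds up to time $\tau_k-S_0$.

\emph{Step 3: the limit.} On $[\tau_k-S_0,\tau_k+S]$, \eqref{rel} and \eqref{z} keep $\sA$ bounded. So $\|u\|_\infty$ and $\|\omega_k\|$ are bounded, which completes the first claim.

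Take any sequence of triggered vortices with $k\to\infty$ and $e^{i\Theta_k}\to e^{i\Theta}$. The field $u-v_k$ is bounded in $L^2$, and its divergence and curl tend to zero in $L^4_{\rm loc}$. It therefore tends to zero locally uniformly. By item 2 of Proposition~\ref{apriori}, a subsequence of $\omega_k(\tau_k+\cdot)$ converges weakly in $\cH$, locally uniformly in time. The velocities converge in $L^2$. The limit is a bounded solution of the incompressible equations, and by \eqref{gr} it is escaping with phase $\Theta$. The uniqueness in Lemma~\ref{escape} gives the second claim.
\end{proof}

\subsection{The scheme triggers vortex \texorpdfstring{$n$}{n}}
The signal from vortex $n+1$ is slightly smaller than $h^2$. We must therefore check that the truncation errors of orders $h$ and $h^2$ do not excite the unstable mode.

\begin{Proposition}\label{start}
Vortex $n$ is triggered, and $a_n=-\frac12\Lambda_n^{-1}R^2\|\bar u\|_2^2\,\kappa_n\,\ep^4\,(1+o(1))$.
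\end{Proposition}
\begin{proof}
We work on $[0,t_*]$ and expand as in \cite{St}. Let $U_1$ solve the Euler system linearized at $\bar U$, with source $\Delta\bar U$ and zero data. It is rotation invariant, and $\|U_1\|_{H^6}\preceq1$ by \eqref{tstar}.

Let $\tilde v$ be the velocity of vortex $n+1$ evolved by $e^{\nu t\Delta}$. It is a circular flow about $X$. Let $\tilde\vr$ be the density that balances its centrifugal force, and put $\tilde U=(\tilde\vr-1,\tilde\vr\tilde v)$. Then $|\tilde v|\preceq\ep$ and $|\tilde\vr-1|\preceq\ep^2$, with Gaussian decay at a scale $\preceq\ep$. Each space derivative costs $\preceq\ep^{-1}$, and each time derivative costs $\preceq1$. In the present units $\ep^2/\nu=r^{1+o(1)}$. So the heat kernel bounds give
\begin{equation}\label{heat}
\|\tilde U\|_1\preceq\ep^3,\qquad\int_0^{t_*}\|\nabla\tilde v\|_\infty\,dt=o(1),\qquad\int_0^{t_*}\|\tilde v\|_2^2\,dt\le r^{1/2}\ep^4 .
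\end{equation}

The function $V=\bar U+\nu U_1+\tilde U$ solves $\partial_tV+\Div\ff(V)=\nu\Delta V$ with a residual $\preceq\ep^3$ in $L^2$. The largest terms are $(\partial_t-\nu\Delta)\tilde\vr$ and the interaction of $\nu U_1$ with $\tilde U$. Also $\|U(0)-V(0)\|_2\preceq\ep^3$. By \eqref{bern},
\[\|\Div F\|_2\preceq h^2+h^{1/2}\|U-\bar U\|_2\preceq\ep^3+\ep\|U-V\|_2 .\]
In the original units, the relative energy inequality for the viscous system has growth rate $C(\|\nabla V\|_\infty+\nu\|\nabla V\|_\infty^2)$, with $C=C(\gamma)$. By \eqref{tstar} and \eqref{heat} we conclude that
\[\|U-V\|_2\preceq\ep^3,\qquad\|U-\bar U\|_2\preceq\ep^2 .\]

Insert this in \eqref{al}. Since $\Phi$ has angular mode $-2$, the rotation invariant state $\bar U+\nu U_1$ contributes nothing to $J$ or to the viscous term. The field $\sum_i\partial_i^3\ff_i(\bar U)$ is invariant under the quarter turn about the centre of the vortex, while $\Phi$ changes sign. So the term of order $h^2$ in $\int\nabla\Phi:F$ also vanishes. For the same reason, averaging vortex $n$ over squares does not change $\alpha(0)$. Up to terms $\preceq\ep^5$, what remains is
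\[\alpha(0)=\alpha_{\rm st},\qquad\alpha'-\Lambda_n\alpha=\nabla\phi(X):\int\tilde v\otimes\tilde v .\]
Hence $|\alpha|\preceq\ep^4$ on $[0,t_*]$. By \eqref{kappa}, \eqref{abar} and \eqref{heat}, $a_n=\alpha_{\rm st}(1+o(1))$. Finally $\int\bar u\otimes\bar u=\frac12\|\bar u\|_2^2\,\mathbb I$.
\end{proof}

The last two propositions hold for every large $B$. So escaping solutions exist, and by uniqueness they do not depend on $B$. \emph{We now fix a large $B$ such that $R=B^3$ satisfies \eqref{I}.}

\subsection{Transmission by sound}
\begin{Proposition}\label{relay}
Let $k_0\le k<n$, with $k_0$ large. If vortex $k+1$ is triggered, then so is vortex $k$, and
\begin{equation}\label{map}
a_k=R\,\ep^4\kappa_k\,e^{-\Lambda_k\tau_{k+1}/R}\big(I(\Theta_{k+1})+o(1)\big).
\end{equation}
\end{Proposition}
\begin{proof}
We work on $[0,t_*]$ and drop errors of size $\ep^{100}$. These include the $\omega_j$ with $j\ge k+2$, measured in $L^1\cap L^{16}$. Write $v=v_{k+1}$ and $w=v+v'$.

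\emph{Step 1: rough bounds.} By \eqref{rel} and \eqref{tstar}, $E\preceq\ep^4$. Interpolating with Proposition~\ref{apriori} and using \eqref{z}, we find
\[\|w\|_\infty+\|z\|_\infty\preceq\ep^{2/3},\qquad\|\vr'\|_\infty\preceq\ep,\qquad\|\Div u\|_{16}\preceq\ep^{1/4},\qquad\|z\|_2\preceq\ep^2 .\]
Hence $\|\nabla v'\|_{16}\preceq\ep^{1/4}$. The vorticity $\omega_{k+1}$ has mean zero. Its support has diameter $\preceq\ep$ and lies at distance $\preceq\ep^{2/3}$ from $X$. Thus $\|v\|_2\preceq\ep^2$ and $\|v\|_\infty\preceq\ep$. For $|x-X|\ge\ep^{1/2}$,
\begin{equation}\label{dip}
|\Delta^{-1}\omega_{k+1}|\preceq\ep^3|x-X|^{-1},\qquad|v|\preceq\ep^3|x-X|^{-2}.
\end{equation}

\emph{Step 2: the small vortex keeps its energy.} The equation for $\omega_{k+1}$ gives
\[\ddt\frac{\|v\|_2^2}2=-\int\nabla(\bar u+v'):\Big(v\otimes v-\frac{|v|^2}2\mathbb I\Big).\]
By \eqref{dip}, its absolute value is $\preceq\ep^6+\|\nabla v'\|_{16}\|v\|_2^{15/8}\|v\|_\infty^{1/8}\preceq\ep^{4+1/8}$. Next, $|\int v\cdot v'|=|\int\Delta^{-1}\omega_{k+1}\curl v'|\preceq\ep^5$. Therefore, up to a term $\preceq\ep^5$,
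\[G:=E_{\rm rel}-\tfrac12\|v\|_2^2\simeq\|v'\|_2^2+\mu^{-2}\|\vr'\|_2^2 .\]
We have $G(0)\preceq\ep^5$. By \eqref{rel}, $G'\le CG+r^{-C}\ep^{4+1/8}$ with $C$ independent of $B$. So $G\preceq\ep^{4+1/8}$ on $[0,t_*]$.

Let $\sT_{k+1}$ be computed from $v$ in the units of vortex $k+1$. We have shown that $\sT_{k+1}(Rt)$ is bounded for $t\le t_*$. Using \eqref{dip} once more,
\[J(t)=R^2\ep^4\,\nabla\phi(X):\Big(\sT_{k+1}(Rt)+\int\bar u\otimes\bar u\Big)+O(r^{-C}\ep^{4+1/16}).\]

\emph{Step 3: the signal.} Integrate \eqref{al} from $\alpha(0)=\alpha_{\rm st}$. This gives $|\alpha|\preceq\ep^4$. By \eqref{abar} and \eqref{tstar}, the constant part of $J$ cancels $\alpha_{\rm st}$, and
\begin{equation}\label{lap}
a_k=R\ep^4\int_0^{Rt_*}e^{-\Lambda_kt/R}\,\nabla\phi(X):\sT_{k+1}(t)\,dt+O(r^7\ep^4).
\end{equation}
For fixed $S$ we have $\tau_{k+1}+S\le26B^{k+2}<Rt_*$. In the original units this time is at most $26d_k/B\ll d_k/c_*$. By Lemma~\ref{dod}, $U_h^k$ and $U_h^{k+1}$ agree near $x_{k+1}$ until then, up to an exponentially small error. So on $[0,\tau_{k+1}+S]$, the conclusions of Proposition~\ref{growth} hold for the present $\sT_{k+1}$. Afterwards it is bounded, by Step 2.

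Since $\sigma_k/R<\sigma'$, dominated convergence in \eqref{lap} gives the main term of \eqref{map}. We have $e^{-\sigma_k\tau_{k+1}/R}\ge r^{1/2}$, and $|I|\ge\big||l_1|-|l_2|\big|>0$. By \eqref{kappa}, the main term dominates the remainder in \eqref{lap}, and $r^6\ep^4\le|a_k|\le\ep^4$.
\end{proof}

\section{Proof of Theorem~\ref{main}: Non-convergence of the Scheme}\label{proof1}
\subsection{Compactness}
By Lemma~\ref{dod} and continuation, the periodic numerical solution on the mesh $h_n$ exists on $[0,T]$. On the period cell centred at the origin, it is exponentially close to $U_{h_n}^{k_0}$. Proposition~\ref{apriori} gives item 2 for large $k_0$.

The same proposition bounds the interpolants in $W^{1,p}$ in space and time, for all finite $p\ge2$. They differ from $U_{h_n}$ by $O(h_n/r_n)$, and their residuals in \eqref{mod} tend to zero. This gives uniform compactness, and each limit solves \eqref{P1} with datum $U_0$. The chain rule in $W^{1,p}$ gives conservation of energy. So item 3 holds for every subsequence of $(h_n)$.

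\subsection{Prescribing the phase}
By Propositions~\ref{start} and \ref{relay}, all vortices $k_0\le k\le n$ are triggered, for every choice of $(s_j)$. Fix $k$ and all parameters except $s=s_{n+1}$, which varies in $[e^{-(n+1)^2},1]$. The mesh $h_n$ does not depend on $s$. Neither do $\Phi$, $\Lambda_j$ and $\kappa_j$ for $j\le n$. The scheme is an ordinary differential equation, so each $a_j$ is continuous in $s$. Since $a_j\ne0$, the phases $\Theta_j$ have continuous real lifts.

By definition, $\Theta_j=\arg a_j-(\im\Lambda_j/\sigma_j)\log|a_j|$. Proposition~\ref{start} therefore gives
\[\Theta_n=\text{const}-4(\im\Lambda_n/\sigma_n)\log s+o(1).\]
So $\Theta_n$ changes by at least $n^2$ between the endpoints.

For $j<n$, the factor $e^{-\Lambda_j\tau_{j+1}/R}$ in \eqref{map} does not affect $\Theta_j$. With $b_j=I(\Theta_{j+1})+o(1)$, we get
\[\Theta_j=\text{const}+\arg b_j-(\im\Lambda_j/\sigma_j)\log|b_j|=\text{const}\pm\Theta_{j+1}+O(1).\]
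Here the constants do not depend on $s$, and the second equality uses $|l_1|\ne|l_2|$. Hence $\Theta_k$ changes by at least $n^2-Cn$. For large $n$, the intermediate value theorem lets us give $e^{i\Theta_k}$ any prescribed value on the unit circle.

\subsection{The diagonal choice}
Take pairs $(k_i,\vartheta_i)$ such that, for every $k\ge k_0$, every point of the unit circle is a limit of $e^{i\vartheta_i}$ along a subsequence with $k_i=k$. Start with all $s_j=1$. At step $i$, choose $n_i>\max(k_i,n_{i-1}+1)$ large. Then change only $s_{n_i+1}$, so that $e^{i\Theta_{k_i}}=e^{i\vartheta_i}$ on the mesh $h^i:=h_{n_i}$.

This change of the datum tends to zero as $n_i\to\infty$, and on each earlier mesh the solution depends continuously on the datum. So we can take $n_i$ so large that the earlier phases move by at most $2^{-i}$. Let $U_0$ be the resulting datum. For it,
\[|e^{i\Theta_{k_i}}-e^{i\vartheta_i}|\le2^{-i}\qquad\text{on the mesh }h^i .\]

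Fix $k$. In the original units, $t_*$ is the time $t_k=10(2C_1+7)d_k\ll d_{k-1}/c_*$. By Lemma~\ref{dod}, at this time $U_h^k$ agrees with $U_h$ in $B(0,d_{k-1}/2)$ and with $U_\infty$ outside $B(0,d_{k-1}/4)$, up to errors that vanish with $h$. Hence
\[a_k-\mathfrak a_k(U_{h^i}(t_k))\to0\qquad(i\to\infty),\]
where $\mathfrak a_k$ is an affine functional given by a fixed smooth test function.

The numbers $a_k$ lie in a fixed compact annulus, on which $e^{i\Theta_k}$ is a continuous function of $a_k$. So for every point of the unit circle there is an accumulation point $U$ of $(U_{h^i})$ for which $\mathfrak a_k(U(t_k))$ has that phase. Different phases give continuous solutions that differ at time $t_k$. Since $t_k\to0$ as $k\to\infty$, item 4 follows.\qed

\section{Proof of Theorem~\ref{second}: Noise and Averages}\label{proof2}
For a transversal noise, look for a solution of \eqref{scheme} independent of $x_3$. Then $(\vr,m_1,m_2)$ solves the deterministic planar scheme. The component $m_3$ solves a finite system of stochastic differential equations with globally Lipschitz coefficients. This gives a solution on $[0,T]$. It is the only one, since the coefficients of \eqref{scheme} are locally Lipschitz for positive density.

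Thus $\vr_{h^i}$ is the deterministic density of Theorem~\ref{main}. It suffices to show that two accumulation points with the same density $\vr$ coincide. Suppose this for a moment. Then two accumulation points have different densities, and a test function that separates them proves item 1.

In fact we need only find two accumulation points with different densities, and we do this directly. Fix a large $k$ and use the units of Section~\ref{casc}, at time $\tau_k+t$ with $t\le-S_0$ fixed. Taking the divergence of the momentum equation gives
\[\mu^{-2}\Delta p(\vr)=-\Div\Div(\vr u\otimes u)+\partial_t^2\vr\]
for every accumulation point. Let $\eta(t)$ be a test function, and let $\chi_0$ be a radial cutoff equal to $1$ on $B_{1/\sqrt\mu}$ and supported in $B_{2/\sqrt\mu}$. For $\varphi\in C_c^\infty$ of angular mode $\pm2$, test this identity with $\eta\chi_0\Delta^{-1}\varphi$. Here $\Delta^{-1}\varphi=O(|x|^{-2})$ and $\|\vr-1\|_2\lesssim\mu$. The cutoff error is therefore $O(\mu^{1/2})$, and the term $\partial_t^2\vr$ contributes $O(\mu)$.

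By Step 3 of Proposition~\ref{growth}, the second angular mode of $\mu^{-2}p(\vr)$, shifted by $\tau_k$, is thus within $o(1)$ in $\mathcal D'$ of that of the pressure of the escaping solution with phase $\Theta_k$. For very negative $t$, the latter is $2\re(e^{i\Theta_k+\Lambda t}\pi_0)+O(e^{2\sigma t})$. The linearized pressure $\pi_0$ is nonzero, because $\nabla\pi_0=-\Lambda\BS g_0\ne0$ for $r\ge2$.

Suppose all accumulation points had the same density. Take two with opposite phases $\Theta_k$ and escape times $\tau\le\tau'$, and compare their pressures near time $\tau+t$, for fixed very negative $t$. If $\tau'-\tau$ is large, the second one has a negligible second mode by \eqref{gr} and the same test. Otherwise we obtain
\[|1+e^{-\Lambda(\tau'-\tau)}|\lesssim e^{\sigma t}+o(1).\]
In both cases we reach a contradiction, since $\inf_{s\ge0}|1+e^{-\Lambda s}|>0$. So two accumulation points have different densities, and item 1 follows without the provisional uniqueness statement.

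For item 2, let $V\ne V'$ be two accumulation points. Select a subsequence that follows approximations of $V$ and of $V'$ in alternating blocks of rapidly increasing length. Its Ces\`aro means accumulate at both $V$ and $V'$. With blocks of length one, the averaged Young measures converge to $\frac12(\delta_V+\delta_{V'})$. This is not a Dirac mass on the nonempty open set $\{V\ne V'\}$.\qed

\end{document}
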